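\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\title[Mean-field limit with a fractional force]{On the mean-field limit from arbitrary configurations with a force of fractional regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Dobrushin's theorem from Lipschitz forces to continuous forces with a fraction of a derivative. In dimension three, $W^{s,p}$ regularity with $s>\max(1/2,2/p)$ suffices, and so does any H\"older exponent above $1/2$. Newton's equations then converge to the Vlasov equation for all times, from every sequence of configurations that converges weakly to a bounded, compactly supported density. The threshold is sharp for $p\le4$. In particular the limit can fail for a $C^1$ potential whose gradient is in $BV$.
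\end{abstract}

\maketitle

\section{Introduction}

We study the system of $N$ particles
\begin{equation}\label{newton}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j=1}^N K(X_i-X_j),
\end{equation}
and its expected limit, the Vlasov equation
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+(K*\rho)\cdot\nabla_vf=0,\qquad \rho=\int f\,dv .
\end{equation}
Positions belong to $\RR^d$ or $\TT^d$, with $d\ge3$, and the force $K$ is bounded and continuous. We ask how regular $K$ must be for convergence of the empirical measure $\mu^N_t=\frac1N\sum\delta_{(X_i(t),V_i(t))}$ at time $0$ to imply its convergence at later times.

For fixed $N$, rough forces are handled by the theory of DiPerna and Lions \cite{DPL}, extended to $BV$ by Bouchut \cite{Bou} and Ambrosio \cite{Amb}. Hauray \cite{Hau} solved the $N$-particle Liouville equation for a pair force in $BV_{loc}$ outside the origin. Champagnat and Jabin \cite{CJ} constructed the flow for bounded forces in $H^{3/4}$. These results concern almost every initial datum, and their estimates depend on $N$.

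For Lipschitz $K$, the limit $N\to\infty$ is due to Braun and Hepp \cite{BH} and to Dobrushin \cite{Dob}, whose stability estimate applies to all initial configurations. Later results are of two kinds. Those of the first kind need random initial data, independent or nearly so. They cover bounded forces \cite{JW}, square integrable forces \cite{BDJ}, further singular forces \cite{DJ} and, for short times, the Coulomb and Newton forces \cite{HL}. Those of the second kind are deterministic and use a special structure: a point singularity with well separated particles \cite{HJ}, dimension one \cite{Hau2}, a jump across a regular boundary \cite{CCHS}, or monokinetic data \cite{Ser}. To our knowledge, Dobrushin's theorem was not known for any H\"older class below Lipschitz.

We assume that, for some $0<s\le1$ and $1\le p\le\infty$,
\begin{equation}\label{besov}
\|(\chi K)(\cdot+h)-\chi K\|_{L^p}\le C_\chi|h|^s\qquad\text{for all }\chi\in C_0^\infty,\ h\in\RR^d .
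\end{equation}
This holds if $K\in W^{s,p}_{loc}$ or $K\in C^s_{loc}$. Theorem \ref{main} gives Dobrushin's conclusion, for all times and for merely bounded, compactly supported limiting data, as soon as
\begin{equation}\label{thr}
s>\max\Big(\frac{d-1}{p},\ \frac{d-2}{d-1}\Big).
\end{equation}
Theorem \ref{counter} shows that the limit can fail when $s<(d-1)/p$, even for an even potential. So \eqref{thr} is sharp, apart from the case of equality, for $p\le(d-1)^2/(d-2)$. For instance, the critical exponent for $W^{1,p}$ forces is $p=d-1$. The $BV$ condition of \cite{Hau}, which is enough for each $N$, is therefore not enough for the deterministic limit. We do not know whether \eqref{thr} is sharp for larger $p$, and we do not treat unbounded forces.

Since \eqref{newton} may have several solutions, we use a notion of solution that includes them all.

\begin{defn}
A measure solution of \eqref{vlasov} is the family of laws $\mu_t$ of $(X(t),\dot X(t))$, where $X$ is a random $C^2$ curve satisfying
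$$\ddot X(t)=\int K(X(t)-x)\,d\mu_t(x,v).$$
\end{defn}

The empirical measure of any solution of \eqref{newton} is a measure solution.

\begin{defn}
The Prokhorov distance $d_P(\mu,\nu)$ is the infimum of the $\delta>0$ for which $\mu$ and $\nu$ have a coupling $(z,\bar z)$ with $\mathbb P(|z-\bar z|>\delta)\le\delta$. It metrizes weak convergence.
\end{defn}

As in \cite{CJ}, we integrate the oscillations of $K$ along trajectories. The new difficulty is that each particle can be displaced arbitrarily within a distance $\delta$ of its characteristic. It could then follow a path on which much finer oscillations of $K$ add up. The next estimate shows that this cannot happen for many particles at once. Below, $\Delta$ denotes the difference between the values of a quantity at two indices $\omega,\bar\omega$.

\begin{thm}\label{tubes}
For $m\ge2$ there is $\kappa_m>0$ with the following property. Let $0<\eps\le\delta\le1/2$ be powers of $2$, let $J$ be a compact interval of length at most $1$, and let $(\Omega,\mm)$ be a finite measure space. Consider measurable families of curves $Y_\omega=(y_\omega,z_\omega)\in C^1(J;\RR^m\times\RR)$ and of labels $b_\omega\in\RR^m$, with $|z_\omega|,|b_\omega|\le C_0$. Suppose that, for all $\xi,\xi_0\in J$ and all pairs of indices,
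\begin{itemize}
\item[(H1)] $\mm\{(Y_\omega(\xi),b_\omega)\in Q\}\le C_0\delta^{2m+1}$ for every cube $Q$ of side $\delta$;
\item[(H2)] $|\Delta Y'(\xi)-(\Delta b,0)|\le\kappa_m|\Delta b|+C_0(\delta+|\Delta Y(\xi_0)|)$;
\item[(H3)] $|\Delta Y'(\xi)-\Delta Y'(\xi_0)|\le C_0(\delta+|\Delta Y(\xi_0)|+|\Delta b|\,|\xi-\xi_0|)$.
\end{itemize}
Let $\psi$ be a Schwartz function with $\hat\psi$ supported in $\{1/4\le|\zeta|\le4\}$. For $E\subset\Omega$ and $|a|\le\mathbf 1_E$, set
$$\varrho(\xi,y)=\int a(\omega)\,\eps^{-m}\psi\Big(\frac{y-y_\omega(\xi)}\eps\Big)\,d\mm(\omega).$$
Then for every $\eta>0$,
\begin{equation}\label{L2}
\|\varrho\|^2_{L^2(J\times\RR^m)}\le C(m,C_0,\psi,\eta)\,\delta^{-\eta}\,(\eps+\delta^m)\,(\delta/\eps)^m\,\mm(E).
\end{equation}
\end{thm}

For $\eps=\delta$ this is the gain of half a derivative familiar from velocity averaging \cite{GLPS}. For $\eps\ll\delta$ it is a Kakeya-type estimate. The induction on scales in its proof is modelled on the high--low argument of Guth, Solomon and Wang \cite{GSW} for well spaced straight tubes. Our exponent $d-1$ is the analogue of the exponent $d$ that governs almost everywhere uniqueness of trajectories for Sobolev vector fields \cite{CC,BCD,Kum}. The multiscale construction in \cite{Kum} is a precursor of the one in Section \ref{s4}.

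\section{Existence and stability of the solutions of the Vlasov equation}

\begin{thm}\label{main}
Let $d\ge3$, and let $K$ be bounded, continuous and satisfy \eqref{besov} and \eqref{thr}. Let $f^0$ be a bounded probability density with compact support. Then \eqref{vlasov} has a global measure solution $f$ with initial datum $f^0$. It satisfies $\|f_t\|_\infty\le\|f^0\|_\infty$ and is transported by a flow that is Lipschitz on $\operatorname{supp}f^0$. For each $T$ there is $C$ such that every measure solution $\mu$ satisfies
\begin{equation}\label{stab}
\sup_{0\le t\le T}d_P(\mu_t,f_t)\le C\,d_P(\mu_0,f^0).
\end{equation}
In particular, $f$ is the only measure solution with datum $f^0$. If $\mu^N_0\rightharpoonup f^0$, then $\mu^N_t\rightharpoonup f_t$ for all $t$ and for any choice of solutions of \eqref{newton}.
\end{thm}

The case of the torus follows by lifting, so we work in $\RR^d$. Fix $T$. A curve is called \emph{admissible} if $|\ddot X|\le\|K\|_\infty$ and $|X|+|\dot X|\le R$. Here $R$ is chosen so that this bound holds on $[0,T]$ for all such curves starting in $\operatorname{supp}f^0$. For an interval $I$, put
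$$[h]_I=\sup_I|h|+\int_I|\dot h| .$$
A random admissible curve $X_\omega$ is called \emph{$\kappa$-regular} on $I_0$ if the law of $(X_\omega,\dot X_\omega)(t)$ has density at most $\|f^0\|_\infty$ for each $t$, and if any two of its realizations satisfy
\begin{equation}\label{reg}
\osc_I\Delta\dot X\le\kappa\,[\Delta X]_I\qquad\text{for all intervals }I\subset I_0 .
\end{equation}

\begin{prop}\label{key}
There is $\kappa\in(0,1/8)$ such that for every $\gamma>0$ there is $\tau\in(0,1/8)$ with the following property. Suppose $|I_0|\le\tau$ and $X_\omega$ is $\kappa$-regular on $I_0$. Let $X,\bar X$ be admissible on $I_0$, and let $I\subset I_0$ and $r>0$. Then
\begin{align}
\EE\sup_{|h|,|\dot h|\le r}\Big|\int_I\big(K(X-X_\omega+h)-K(X-X_\omega)\big)dt\Big|&\le\gamma r,\label{k1}\\
\EE\,\Big|\int_I\big(K(\bar X-X_\omega)-K(X-X_\omega)\big)dt\Big|&\le\gamma\,[\bar X-X]_I .\label{k2}
\end{align}
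The supremum is over $C^1$ functions $h$. The same $\kappa$ and $\tau$ work for all mollifications of $K$ at scales less than $1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\gamma=\kappa/2$.

{\bf Step 1.} Existence. \\
Mollify $K$ and consider the characteristics of the corresponding solution that start in $\operatorname{supp}f^0$. The field is Lipschitz, so they are $\kappa$-regular on all intervals of some length $\tau_*>0$. If $\tau_*\le\tau$, then \eqref{k2} gives \eqref{reg} on these intervals with $\kappa/2$ in place of $\kappa$. Cutting an interval into two halves, we get $\kappa$-regularity on intervals of length $2\tau_*$. After finitely many doublings it holds on intervals of length $\tau$, whatever the mollification.

By \eqref{reg}, the flows are uniformly Lipschitz on $[0,T]\times\operatorname{supp}f^0$. A uniform limit of a subsequence defines a measure solution $f$. Its characteristics $X_\omega$ are again $\kappa$-regular on intervals of length $\tau$.

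{\bf Step 2.} Stability. \\
Let $\delta>d_P(\mu_0,f^0)$. Couple $X_\omega$ with a random curve $\bar X_\omega$ representing $\mu$, so that the initial states are within $\delta$ on an event $\Omega_0$ of probability at least $1-\delta$. Let $r(t)$ be the essential supremum on $\Omega_0$ of
$$\sup_{[0,t]}\max(|\bar X_\omega-X_\omega|,|\dot{\bar X}_\omega-\dot X_\omega|).$$
It is finite because $K$ is bounded.

Fix $\omega\in\Omega_0$ and a time interval $[t_0,t_1]$ of length at most $\tau$. For $\omega'\in\Omega_0$ we have $\bar X_\omega-\bar X_{\omega'}=X_\omega-X_{\omega'}+h$, with $|h|,|\dot h|\le2r(t_1)$. We apply \eqref{k1} to these $\omega'$, and bound the contribution of the others by $2\|K\|_\infty\delta$. This gives
$$r(t_1)\le r(t_0)+(2\gamma+\tau)\,r(t_1)+2\|K\|_\infty\delta .$$
Iterating, we obtain $r(T)\le C\delta$, which is \eqref{stab}. By uniqueness, the solutions built for different $T$ agree.
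\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $m=d-1$, $A=1+2\|K\|_\infty$ and $x_\omega=X-X_\omega$. In \eqref{k2}, put $h=\bar X-X$ and $r=[h]_I$. Both left-hand sides are at most $A\tau$, so it is enough to consider $r$ below a small $r_0$. We may then suppose that $K$ has compact support, and we call $\varpi$ its modulus of continuity. We may also suppose $p<\infty$. Then $p>m\ge2$, and \eqref{besov} holds with exponent $2$ as well.

We prove that, for some $\eta>0$ and every $\Lambda=2^{l_0}\ge1$, both left-hand sides are
\begin{equation}\label{goal}
\lesssim r\,\big(\Lambda\tau+\Lambda^{-\eta}+\varpi(C\tau+r)\big).
\end{equation}
The proposition follows by choosing $\Lambda$, then $r_0$, then $\tau$. The constants $c$ and $\kappa$ below are small in terms of $d,A,R$ only.

{\bf Step 1.} Splitting according to the relative speed. \\
For each $\omega$, consider the maximal dyadic subintervals $W$ of $I_0$ such that $A|W|\le c|\dot x_\omega(\inf W)|$. Let $w$ be the power of $2$ with $w\le|\dot x_\omega(\inf W)|<2w$. By maximality, either $W=I_0$ or $|W|\approx w$. So for a given $w$ there are $\lesssim1+\tau/w$ possible intervals $W$, of total length $\lesssim\tau$.

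We keep only the intervals with $w\ge c^{-2}\sqrt r$. Outside them $|\dot x_\omega(t)|\lesssim\sqrt r$. By the density bound, these times contribute $\lesssim\tau r^{d/2}$.

In case \eqref{k2}, let $\theta=\sup_I|\dot h|$. We also discard the intervals with $cw<\theta$. If there is one, then $\theta>\sqrt r/c$. Since $\dot h$ is $A$-Lipschitz, this forces $|I|\le2r/\theta$. On these intervals $|\dot x_\omega|\lesssim\theta$, so they contribute $\lesssim(r/\theta)\,\theta^d\,\varpi(r)\lesssim r\varpi(r)$. In both cases we now have $|\dot h|\le cw$ on $I$.

For each $(W,w)$, divide the corresponding $\omega$ into $O(1)$ classes, in each of which $\dot x_\omega(\inf W)$ stays in a ball of radius $cw$. We claim that a class contributes, on $I\cap W$,
\begin{equation}\label{class}
\lesssim r\,w^{d-1}\Theta,\qquad \Theta=\Lambda|W|/w+\Lambda^{-\eta}+\varpi(C\tau+r).
\end{equation}
Since $d\ge3$, the sum of $w^{d-2}$ over dyadic $w\lesssim1$ converges. So \eqref{class} implies \eqref{goal}.

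{\bf Step 2.} Rescaling, and passage to graphs. \\
Fix a class. Divide times by $w$ and positions by $w^2$, and rotate. We keep the names $x_\omega,h,I,W$. Now $W=[0,\tau']$ with $A\tau'\le2c$, we have $|\ddot x_\omega|\le A$, and all velocities are within $O(c)$ of one vector $ue_1$, with $1\le u\le2$. Inequality \eqref{reg} holds with $O(\kappa)$ in place of $\kappa$.

Put $r'=r/w^2$. Then $[h]_{I\cap W}\lesssim r'$ and $|\dot h|\le c$, and in case \eqref{k1} also $|\dot h|\lesssim r'$. The rescaled force $G$ is bounded and satisfies
\begin{equation}\label{Gb}
\|G(\cdot+e)-G\|_{L^q}\lesssim w^{-2d/q}|e|^s,\qquad q\in\{2,p\}.
\end{equation}
By \eqref{reg}, a curve of the class is determined by its state at time $0$. Let $\langle\cdot\rangle$ be $w^{2d}$ times the Lebesgue integral over these states, so that $\langle1\rangle\lesssim1$. The probability is at most $Cw^d\langle\cdot\rangle$. Thus \eqref{class} reduces to
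\begin{equation}\label{goal2}
\Big\langle\sup\Big|\int_{I\cap W}\big(G(x_\omega+h)-G(x_\omega)\big)dt\Big|\Big\rangle\lesssim r'\Theta ,
\end{equation}
with no supremum in case \eqref{k2}.

Write $x=(\xi,y)\in\RR\times\RR^m$. The curve $x_\omega$ is a graph $y_\omega(\xi)$, and it reaches the abscissa $\xi$ at a time $t_\omega(\xi)$. The curve $x_\omega+h$ is also a graph. Over $I\cap W$, their ranges of abscissae differ by a set of measure $O(r')$. On the common range $J_*$, write the second graph as $y_\omega+g$.

The two curves reach a given abscissa at times that differ by $O(r')$. So their velocities there differ by at most $|\dot h|+O(r')$. It follows that $\sup|g|+\int|g'|\lesssim r'$, that $\sup|g'|\lesssim r'$ in case \eqref{k1}, and that the two densities $dt/d\xi$ differ by $O(r')$ in $L^1(J_*)$. Subtract from $G$ its value at one point of the curve and change variables. The integral in \eqref{goal2} becomes
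$$\int_{J_*}\big(G(\xi,y_\omega+g)-G(\xi,y_\omega)\big)\,t_\omega'(\xi)\,d\xi+O\big(r'\varpi(C\tau+r)\big).$$
The factor $t'_\omega$ is bounded and has bounded variation. We remove it by an integration by parts, at the price of a supremum over the subintervals of $J_*$.

{\bf Step 3.} Reduction to a maximal estimate. \\
Let $G_l$ be the Littlewood--Paley piece of $G$ in the variable $y$, with frequencies $2^{l-1}\le|\zeta|\le2^{l+1}$. Define
$$\cN_j(F)(\omega)=\sup\Big|\int_JF(\xi,y_\omega(\xi)+g(\xi))\,d\xi\Big|,$$
where $J$ runs over the intervals on which $y_\omega$ is defined and $g$ over the $C^1$ functions with $|g|,|g'|\le2^{-j}$. We prove in Steps 4 and 5 that
\begin{equation}\label{max}
\langle\cN_j(F)\rangle\lesssim2^{-j}2^{-\eta l}\qquad\text{for }l\ge j\ge1\text{ and }F\in\{G_l,\ 2^{-l}\nabla_yG_l\}.
\end{equation}

Assume this for now. If $r'\gtrsim1/\Lambda$, the trivial bound $C\tau'$ gives \eqref{goal2}. Otherwise choose $j>l_0$ with $2^{-j}\approx r'$, and with $2^{-j}$ larger than the above bounds on $g$. We treat three ranges of frequencies.

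The part of $G$ with $l\le l_0$ is $C\Lambda$-Lipschitz in $y$. It contributes $\lesssim\Lambda\tau'r'$.

For $l_0<l\le j$, put $H(e,\xi)=\int_{\xi_1}^\xi G_l(\xi',y_\omega(\xi')+e)\,d\xi'$. Then
$$\int_{\xi_1}^{\xi_2}\!\big(G_l(\xi,y_\omega+g)-G_l(\xi,y_\omega)\big)d\xi=H(g(\xi_2),\xi_2)-H(0,\xi_2)-\int_{\xi_1}^{\xi_2}\!\nabla_eH(g,\xi)\,g'\,d\xi .$$
This is $\lesssim r'\cN_l(\nabla_yG_l)$, whose average is $\lesssim r'2^{-\eta l}$.

For $l>j$ we bound the two terms separately. In case \eqref{k1} each is at most $\cN_j(G_l)$. In case \eqref{k2} we use $\cN_j(G_l)$ once for the family $X-X_\omega$ and once for the family $\bar X-X_\omega$, which has the same properties on $W$. The average is again $\lesssim r'2^{-\eta l}$.

The series $\sum G_l$ converges uniformly, so summation gives \eqref{goal2}.

{\bf Step 4.} Verification of (H1)--(H3). \\
Put $\delta=2^{-j}$ and $\eps=2^{-l}$. Fix the value of the first component of $\dot x_\omega(0)$; we integrate over it at the end. Let $b_\omega\in\RR^m$ be the initial slope of the graph, and let $\mm$ be Lebesgue measure in $(x_\omega(0),b_\omega)$. Its total mass is $\lesssim w^{-2d}$.

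Let $Y_\omega=(y_\omega,t_\omega)$. Then $Y'_\omega=P(\dot x_\omega)$, where $P(v)=(v_2,\dots,v_d,1)/v_1$, and at time $0$ we have $\Delta P=(\Delta b,0)$. Take two curves defined at $\xi_0$ and $\xi$. Put $D=|\Delta x(0)|+|\Delta b|$ and $e=|\Delta Y(\xi_0)|$. By \eqref{reg},
$$\sup_W|\Delta\dot x-\Delta\dot x(0)|\lesssim\kappa D,\qquad\sup_W|\Delta x-\Delta x(0)|\lesssim\tau'D .$$
At the time $t_\omega(\xi_0)$ we have $|\Delta x|\lesssim e$. Hence $D\lesssim e+|\Delta b|$ and $\sup_W|\Delta x|\lesssim e+\tau'|\Delta b|$. The first of these inequalities gives (H1).

The two curves reach $\xi$ at times that differ by $\lesssim|\Delta x(t_\omega(\xi))|$. Their velocities at $\xi$ therefore differ by $\Delta\dot x(0)+O(e+(\kappa+\tau')|\Delta b|)$. Each velocity varies by at most $A\tau'$ on $W$. This gives (H2) if $c$ and $\kappa$ are small enough.

On the time interval between $t_\omega(\xi_0)$ and $t_\omega(\xi)$, we have $[\Delta x]\lesssim e+|\Delta b||\xi-\xi_0|$. By \eqref{reg}, the same quantity bounds the oscillation of $\Delta\dot x$ there. It also bounds the difference of the arrival times at both ends. This gives (H3).

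Finally, (H1)--(H3) persist, with a larger $C_0$, when each $y_\omega$ is replaced by $y_\omega+g_\omega$ with $|g_\omega|,|g'_\omega|\le\delta$.

{\bf Step 5.} Proof of \eqref{max}. \\
Choose measurably a function $g_\omega$ and an interval that nearly attain $\cN_j(F)(\omega)$; the supremum can be taken over a countable set. Up to a set of measure $O(\eps^2)$, the interval is a union of standard dyadic intervals of length at least $\eps^2$, with at most two of each length. The omitted set contributes $O(\eps^2)$.

Fix one of the $O(l)$ lengths, one of the two choices, and one component of $F$. Let $E_J$ be the set of $\omega$ that use the dyadic interval $J$. These sets are disjoint. Take $\psi$ even, as in Theorem \ref{tubes}, with $\hat\psi=1$ on $\{1/2\le|\zeta|\le2\}$. Let $a(\omega)$ be the sign of $\int_JF(\xi,y_\omega+g_\omega)\,d\xi$. Then
$$\int_{E_J}\Big|\int_JF(\xi,y_\omega+g_\omega)\,d\xi\Big|\,d\mm=\int_{J\times\RR^m}F\varrho .$$
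Put $B=(\eps+\delta^m)(\delta/\eps)^m$. Interpolating \eqref{L2} with $\|\varrho\|_1\lesssim\mm(E_J)$, we get
$$\|\varrho\|_{q'}\lesssim\delta^{-\eta'}B^{1/q}\,\mm(E_J)^{1/q'}$$
for $q\in\{2,p\}$ and any $\eta'>0$. By \eqref{Gb}, $\|F\|_q\lesssim w^{-2d/q}\eps^s$. H\"older's inequality, also in the sum over $J$, gives
$$\langle\cN_j(F)\rangle\lesssim\eps^2+l\,\delta^{-\eta'}\eps^s\min(B^{1/2},B^{1/p}).$$

Write $\eps=\delta^x$ with $x\ge1$. Then $B\approx\delta^{k(x)}$, where $k(x)=\min(x,m)-m(x-1)$. This function vanishes at $x_0=m/(m-1)\le m$. On $[1,x_0]$ the function $sx+k(x)/2-1$ is affine. Its end values are $s-\frac12$ and $sx_0-1$, and both are positive by \eqref{thr}. On $[x_0,\infty)$ the function $sx+k(x)/p-1$ starts from $sx_0-1$ and has slope at least $s-m/p>0$.

Hence $\eps^s\min(B^{1/2},B^{1/p})\lesssim\delta\eps^{3\eta}$ for some $\eta\in(0,1)$. Taking $\eta'=\eta$ proves \eqref{max}.
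\end{proof}

\section{The estimate for well spaced curves}

\begin{proof}[Proof of Theorem \ref{tubes}]
Put $\nu=\delta^{-2m-1}\mm$, so that the sets in (H1) have $\nu$-measure $O(1)$. Let $L=C_2\delta^{-\eta_1}$, where $C_2$ is large and $\eta_1>0$ is chosen in Step 4. Logarithms of $\delta$ are absorbed in powers of $L$, and the exponent $C$ in $L^C$ depends only on $m$. All scales below are powers of $2$.

{\bf Step 1.} Two quadratic quantities. \\
Choose smooth even functions $\chi,\chi_0\ge0$ as follows. The function $\chi$ equals $1$ on $\{1/4\le|\zeta|\le4\}$ and is supported in $\{1/8\le|\zeta|\le8\}$. The function $\chi_0$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $k$ be the Fourier transform of $\chi\otimes\chi_0$, and let $\nu^a_\xi$ be the image of $a\nu$ under $\omega\mapsto Y_\omega(\xi)$. Set
\begin{align*}
Q_\eps(a)&=\eps^m\delta\int_J\int\chi(\eps\zeta)\chi_0(\delta\zeta')\,|\widehat{\nu^a_\xi}(\zeta,\zeta')|^2\,d\zeta\, d\zeta'\,d\xi\\
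&=\iint a(\omega)a(\bar\omega)\int_Jk\Big(\frac{\Delta y}\eps,\frac{\Delta z}\delta\Big)\,d\xi\,d\nu\,d\nu .
\end{align*}
For $r\le\delta$, tile $\RR^m\times\RR$ by boxes $S$ of size $r^m\times\delta$, and set
$$O_E(r)=\int_J\sum_S\nu\{\omega\in E:Y_\omega(\xi)\in S\}^2\,d\xi .$$
We say that $E$ has \emph{width} $\theta$ if its labels lie in a cube of side $\theta$. For $\delta\le\theta\le1$, (H1) then gives $O_E(r)\le O_E(\delta)\lesssim(\theta/\delta)^m\nu(E)$.

Let $M(\theta)$ be the least number $\ge1$ such that
$$O_E(\delta^2/\theta')\le M(\theta)\,(\theta'/\delta)^{m-2}\,\nu(E)$$
whenever $\delta\le\theta'\le\theta$ and $E$ has width $\theta'$. We shall show that $M(1)$ is smaller than any negative power of $\delta$.

{\bf Step 2.} Counting crossings. \\
Let $\Gamma\ge1$, $\delta\le\theta\le1$ and $r=\delta^2/\theta$. Consider the pairs in $E\times E$ with $|\Delta b|\le\Gamma\theta$ for which $|\Delta y|\le\Gamma r$ and $|\Delta z|\le\Gamma\delta$ at some $\xi_0$. We claim that their $\nu\otimes\nu$ measure is
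\begin{equation}\label{count}
\lesssim\Gamma^CM(\theta)\,(\theta/\delta)^m\,\nu(E).
\end{equation}
By (H2), $|\Delta Y'|\lesssim\Gamma\theta$. So the bounds on $\Delta y$ and $\Delta z$ persist, up to constants, for $|\xi-\xi_0|\le r/\theta$. If this interval contains an end of $J$, then (H1) at that end gives \eqref{count}.

For the other pairs, integrate in $\xi$ and apply $2uv\le u^2+v^2$ to the masses of neighbouring boxes. Their measure is $\lesssim\Gamma^C(\theta/r)\sum O_{E'}(r)$, where $E'$ runs over a partition of $E$ into sets of width $\theta$. Since $\theta/r=(\theta/\delta)^2$, this is \eqref{count}.

{\bf Step 3.} Cancellation in thin slices. \\
Suppose $E$ has width $\theta\le1$, and let $\delta\le\beta\le\theta$ and $\eps\le\min(\delta,\delta^2/\beta)$. We claim that, for $|a|\le\mathbf 1_E$,
\begin{equation}\label{slice}
Q_\eps(a)\lesssim L^C\Big((\theta/\beta)^{m-1}+M(\beta)\,\eps\,\theta^{m-1}\delta^{-m}\Big)\nu(E).
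\end{equation}

Write $\chi=\sum_{i=1}^m\chi_i$, with $\chi_i\ge0$ smooth, even and supported where $|\zeta_i|\ge|\zeta|/(2\sqrt m)$. Each $\chi_i$ defines a nonnegative quadratic form. We treat $i=1$, and still write $k$ for its kernel. Cut $E$ into $(\theta/\beta)^{m-1}$ slices, in each of which every one of $b_2,\dots,b_m$ stays in an interval of length $\beta$. By the Cauchy--Schwarz inequality, it suffices to bound the form on one slice $E'$ by
\begin{equation}\label{one}
L^C\big(1+M(\beta)\,\eps\,\beta^{m-1}\delta^{-m}\big)\,\nu(E').
\end{equation}

For a pair, let $\Gamma$ be the minimum over $J$ of $\max(|\Delta y|/\eps,|\Delta z|/\delta)$. By (H1) and (H2), the partners of a given $\omega$ with a given size of $\Gamma\ge1$ have measure $\lesssim\Gamma^{m+1}\delta^{-2m-1}$. Since $k$ decays rapidly, the pairs with $\Gamma>L$ contribute $O(\nu(E'))$.

For the other pairs, choose $\xi_0$ where $|\Delta y|\le L\eps$ and $|\Delta z|\le L\delta$, and put $\vartheta=|\Delta b|$. If $\vartheta\le L^2\delta$, then $|\Delta Y|\lesssim L^2\delta$ on all of $J$. By (H1), these pairs contribute $\lesssim L^C\nu(E')$.

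Now let $\vartheta>L^2\delta$. By (H2),
\begin{equation}\label{dir}
|\Delta Y'-(\Delta b,0)|\le2\kappa_m\vartheta\quad\text{on }J .
\end{equation}
So the component of $\Delta y$ along $\Delta b$ moves monotonically, with speed at least $\vartheta/2$. Therefore $\int_J|k|\,d\xi\lesssim\eps/\vartheta$. Let $C_1=C_1(m)$ be large. For each dyadic size $\vartheta\le C_1\beta$, apply \eqref{count} with $\min(\vartheta,\beta)$ in place of $\theta$. These pairs contribute
$$\lesssim L^CM(\beta)\,(\eps/\vartheta)(\vartheta/\delta)^m\,\nu(E'),$$
which is within \eqref{one}.

It remains to treat $\vartheta>C_1\beta$. Then $\Delta b$ is nearly parallel to $e_1$. If $C_1$ is large and $\kappa_m$ small, \eqref{dir} and $\eps\le\delta$ show that
$$\zeta\cdot\Delta y'(\xi_0)/\eps+\zeta'\Delta z'(\xi_0)/\delta\ne0\qquad\text{on the support of }\chi_1\otimes\chi_0 .$$
Hence the integral of $k(\cdot/\eps,\cdot/\delta)$ along the whole tangent line to $\Delta Y$ at $\xi_0$ is zero.

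Put $\ell=4L\eps/\vartheta$. On the curve and on the line, the part $|\xi-\xi_0|>\ell$ contributes $O(L^{-n})$ for every $n$, which is negligible as before. For $|\xi-\xi_0|\le\ell$, (H3) shows that the curve is within $C\ell L\delta$ of the line. The kernel is $C/\eps$-Lipschitz. So, if $\xi_0$ is at distance more than $\ell$ from the ends of $J$,
$$\Big|\int_Jk\,d\xi\Big|\lesssim L^3\eps\delta/\vartheta^2+L^{-n}.$$

We now count the partners of $\omega$ with $|\Delta b|\approx\vartheta$. Their labels lie in $\lesssim(\vartheta/\delta)(\beta/\delta)^{m-1}$ cubes of side $\delta$. Each partner satisfies $|\Delta Y|\lesssim L\delta$ at one of the $O(\vartheta/\delta)$ points of a grid of mesh $\delta/\vartheta$ in $J$. By (H1), their measure is $\lesssim L^C(\vartheta/\delta)^2(\beta/\delta)^{m-1}$. Their contribution is thus $\lesssim L^C\eps\beta^{m-1}\delta^{-m}$.

If instead $\xi_0$ is within $\ell$ of an end of $J$, then $|\Delta Y|\lesssim L\delta$ at that end. The count loses its last factor $\vartheta/\delta$, and the bound $\eps/\vartheta$ for the integral gives the same result. This proves \eqref{one}, and so \eqref{slice}.

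{\bf Step 4.} Induction on the width. \\
Fix an integer $n_0$ and let $D\approx\delta^{-1/n_0}$. For $\theta\le D\delta$, Step 1 gives $M(\theta)\lesssim D^2$.

Let $\theta>D\delta$, let $E$ have width $\theta$, and put $r=\delta^2/\theta$. The indicator of the difference set of a box $S$ is dominated by a nonnegative function whose Fourier transform is $O(r^m\delta)$ and is supported in $\{|\zeta|\le1/r,\ |\zeta'|\le1/\delta\}$. Decomposing this region dyadically in $\zeta$, we find
$$O_E(r)\lesssim(r/\delta)^m(\theta/\delta)^m\nu(E)+\sum_{r\le\eps\le\delta}(r/\eps)^m\,Q_\eps(\mathbf 1_E).$$
The first term comes from $|\zeta|\le1/\delta$ and (H1), and it equals $\nu(E)$. In the sum, use \eqref{slice} with $\beta=\min(\theta/D,\delta^2/\eps)$. We have
$$(r/\eps)^m(\theta/\beta)^{m-1}\le D^{m-1},\qquad(r/\eps)^m\,\eps\,\theta^{m-1}\delta^{-m}\le(\theta/\delta)^{m-2}.$$
Thus $M(\theta)\lesssim L^C\big(D^{m-1}+M(\theta/D)\big)$. After $O(n_0)$ iterations we get $M(1)\lesssim D^mL^{Cn_0}$. Choose $n_0$ large, and then $\eta_1$ small, so that $L^CM(1)\lesssim\delta^{-\eta}$.

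{\bf Step 5.} Conclusion. \\
Split $E$ into $O(1)$ sets of width $1$, and use \eqref{slice} with $\beta=\min(1,\delta^2/\eps)$. Since $m\ge2$ and $\eps\le\delta$, we have $\beta^{1-m}\le1+\eps\delta^{-m}$. Therefore
$$Q_\eps(a)\lesssim\delta^{-\eta}(1+\eps\delta^{-m})\,\nu(E).$$

Take a Schwartz function $\phi$ on $\RR$, of integral $1$, with $\hat\phi$ supported in $[-1,1]$. Define $\tilde\varrho(\xi,y,z)$ like $\varrho$, with the extra factor $\delta^{-1}\phi((z-z_\omega(\xi))/\delta)$. By Plancherel's identity, $\|\tilde\varrho\|_2^2\lesssim\eps^{-m}\delta^{4m+1}Q_\eps(a)$. This is bounded by the right-hand side of \eqref{L2}.

Finally, $\varrho=\int\tilde\varrho\,dz$. On $|z|\le C_0+1$ we use the Cauchy--Schwarz inequality. By Minkowski's inequality, the rest of the integral has $L^2$ norm $\lesssim\delta^n\eps^{-m/2}\mm(E)$ for every $n$. Its square is absorbed in \eqref{L2} too, once $\mm(E)\lesssim1$. We can always reduce to that case. Indeed, split $E$ according to the unit cube containing $y_\omega(\inf J)$. Each piece has mass $O(1)$ by (H1). By (H2), the curves of two pieces whose cubes are at a large distance $\Gamma$ remain at distance $\gtrsim\Gamma$: if $|\Delta Y(\xi_0)|=e$, then $|\Delta Y|\lesssim1+e$ on $J$. The cross terms between pieces are therefore $O(\eps^n\Gamma^{-n})$ times the product of the masses, and they sum within \eqref{L2}. The $O(1)$ nearby pieces are handled by the Cauchy--Schwarz inequality.
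\end{proof}

\section{Failure of the limit below the threshold}\label{s4}

We work on $\TT^d$. For $\lambda\in[1,2]$, let $f_\lambda$ be the uniform probability density on $\TT^d\times[-\lambda,\lambda]^d$. It is a stationary solution of \eqref{vlasov} whenever $K$ is a gradient.

\begin{thm}\label{counter}
Let $d\ge3$ and $T>0$. There is an even potential $U\in C^1(\TT^d)$ with the following properties.
\begin{itemize}
\item[i.] $K=-\nabla U$ belongs to $W^{s,p}$ whenever $0<s\le1$, $p\ge1$ and $sp<d-1$. In particular $K\in W^{1,1}$, and \eqref{newton} has a unique measure preserving a.e. flow for each $N$.
\item[ii.] There are $\lambda\in[1,2]$, $c>0$, integers $N_k\to\infty$, and sets $S_k$ of $N_k$-particle configurations, of positive Lebesgue measure, such that along this flow
$$\sup_{S_k}d_P(\mu^{N_k}_0,f_\lambda)\to0,\qquad\inf_{S_k}\ \sup_{t\le T}\,d_P(\mu_t^{N_k},f_\lambda)\ge c .$$
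\end{itemize}
\end{thm}

The particles will gather into fewer and fewer groups. They are steered by forces carried by thin tubes around their relative trajectories. For these forces to derive from a potential, we take them orthogonal to the relative velocities. The next lemma provides them. It is a discrete form of the classical description of the collision invariants of the Landau operator.

Fix a smooth even function $b$ that vanishes for $|v|\le1/2$ and is positive elsewhere. Put $\mathsf a(v)=b(v)(\mathrm{Id}-v\otimes v/|v|^2)$. We denote by $W_\infty$ the uniform transport distance, and we identify a configuration with its empirical measure.

\begin{lem}\label{landau}
There are $\delta_*,C>0$ with the following property. Suppose that $v_1,\dots,v_N$ are within $W_\infty$ distance $\delta_*$ of the uniform law on $[-\lambda,\lambda]^d$, for some $\lambda\in[1,2]$. If $\sum A_i=0$ and $\sum A_i\cdot v_i=0$, then there are vectors $g_{ij}=-g_{ji}$ such that
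$$\frac1N\sum_jg_{ij}=A_i,\qquad g_{ij}\cdot(v_i-v_j)=0,\qquad\max|g_{ij}|\le C\max|A_i| .$$
They depend smoothly on the data, and $g_{ij}=0$ when $|v_i-v_j|\le1/2$.
\end{lem}

\begin{proof}
The symmetric operator $(\mathcal L\phi)_i=\frac1N\sum_j\mathsf a(v_i-v_j)(\phi_i-\phi_j)$ vanishes on the space $\mathcal H$ of the families $(e+tv_i)_i$, with $e\in\RR^d$ and $t\in\RR$. It is enough to show that $\max|\phi_i|\le C\max|(\mathcal L\phi)_i|$ on $\mathcal H^\perp$. We then solve $\mathcal L\phi=A$ in $\mathcal H^\perp$ and take $g_{ij}=\mathsf a(v_i-v_j)(\phi_i-\phi_j)$.

Suppose the bound fails. Then there is a sequence of configurations converging in $W_\infty$ to the uniform law on a cube, with $\phi\in\mathcal H^\perp$, $\max|\phi_i|=1$ and $\mathcal L\phi\to0$. The matrices $\mathsf M(v)=\frac1N\sum_j\mathsf a(v-v_j)$ are uniformly positive near the cube. So $\phi_i=\Phi(v_i)+o(1)$, where the functions
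$$\Phi(v)=\mathsf M(v)^{-1}\frac1N\sum_j\mathsf a(v-v_j)\phi_j$$
are uniformly Lipschitz.

A limit $\Phi$ of these functions is nonzero on the cube, and it is orthogonal there to all functions $e+tv$. Since $\frac1N\sum\phi_i\cdot(\mathcal L\phi)_i\to0$, the vector $\Phi(v)-\Phi(v')$ is parallel to $v-v'$ whenever $|v-v'|>1/2$. Applied to triangles of vertices of the cube, this shows that $\Phi=e+tv$ on the vertices. Every other point is at distance more than $1/2$ from all vertices but at most one, so the formula holds everywhere. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Put $\tau_k=c_02^{-k}$, where $c_0$ is small in terms of $d$ and $T$. We write $x_{ij}=x_i-x_j$, and similarly for other quantities. The \emph{$n$-lattice} of $f_\lambda$ is the set of centres of the $n^{2d}$ congruent cells of its support.

{\bf Step 1.} The induction hypothesis. \\
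We construct smooth even potentials $U_k$, numbers $\lambda_k$, and configurations $Z^k=(x_a,v_a)_{a\le N_k}$ of zero momentum, with four properties. The first three are:
\begin{itemize}
\item[(a)] $W_\infty(Z^k,f_{\lambda_k})\le\delta_k\le\tau_k^3$.
\item[(b)] At some time $T_k\le2\sum_{j<k}\tau_j$, the solution for $U_k$ starting from $Z^k$ is at Prokhorov distance more than $c_1$ from every $f_\lambda$.
\item[(c)] If $|v_{ab}|\ge1/4$, no relative position of this solution equals $x_{ab}$ during $[0,T_k]$, except that of the pair $(a,b)$ at time $0$.
\end{itemize}

To state the fourth, we define paths that lead to $Z^k$. Let $n$ be a large multiple of $N_k$, put $N=n^{2d}$, and let $(y_i,w_i)$ be the $n$-lattice of $f_{\lambda_k}$. By (a), there is a map $\pi$, taking each value $a$ exactly $N/N_k$ times, such that $(y_i,w_i)$ is within $2\delta_k$ of $(x_{\pi(i)},v_{\pi(i)})$.

Write $\tau=\tau_k$. Let $\alpha$ be smooth and nondecreasing on $[0,\tau]$, obtained by scaling from a fixed function. We require that $\alpha=0$ on $[0,\tau/2]$, $\alpha<1$ on $[0,\tau)$, $\alpha(\tau)=1$ and $\alpha'(\tau)=0$. Using nearby lifts to $\RR^d$, put
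\begin{equation}\label{plan}
Y_i(\sigma)=(1-\alpha(\sigma))\big(y_i+(\sigma-\tau)w_i\big)+\alpha(\sigma)\big(x_{\pi(i)}+(\sigma-\tau)v_{\pi(i)}\big).
\end{equation}
Then $|Y_i''|\lesssim\tau$. The fourth property is:
\begin{itemize}
\item[(d)] For all large $n$, $\max_{i,\sigma}\big|\frac1N\sum_j\nabla U_k(Y_{ij}(\sigma))\big|<\tau_k$.
\end{itemize}

We start with $U_0=0$, $\lambda_0=3/2$ and $T_0=0$. For $Z^0$ we take a fine lattice whose positions are slightly moved, so that the $x_{ab}$ with $a\neq b$ are distinct and nonzero. An atomic measure is at positive distance from the compact family $(f_\lambda)$, and this fixes $c_1$.

{\bf Step 2.} General position. \\
Assume (a)--(d) at rank $k$, and take $n$ large. Call $(i,j)$ \emph{fast} if $|w_{ij}|>1/3$. Along \eqref{plan}, velocities vary by $O(\tau^2)$. So the relative curve of any pair with speed at least $1/5$ is embedded. The parents of a fast pair satisfy $|v_{\pi(i)\pi(j)}|\ge1/4$.

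Add to $Y_i$ a very small term $\zeta_i+(1-\alpha)\zeta_i'$. Then subtract from all the $Y_i$ a common translation, vanishing at $\tau$, that makes $\sum Y_i'=0$. This changes neither the relative curves nor the velocities on $[0,\tau/2]$ and at $\tau$. Call \emph{continuation} the solution for $U_k$, on $[0,T_k]$, that starts from $(Y(\tau),Y'(\tau))$. It does not depend on $\zeta'$. For $\zeta=0$ it consists of copies of the solution in (b), so (b) persists for small $\zeta$. We can arrange three further properties.

First, the curves $Y_{ij}([0,\tau])$ with $i\ne j$ are pairwise disjoint and avoid $0$. Indeed, an intersection is a system of $d\ge3$ equations in two times, and it depends submersively on $\zeta$. So this holds for almost every $\zeta$ when $\zeta'=0$, and it persists for small $\zeta'$.

Second, at positive times no relative position of the continuation equals the end point $Y_{ij}(\tau)$ of a fast pair. Fix a small $t_1>0$. For $t\ge t_1$ this follows from (c) when $\zeta$ is small. For $0<t\le t_1$, the pair $(i,j)$ itself is moving away from that point. For any other pair, the difference of the two points depends submersively on $\zeta$, as it does at $t=0$. So almost every small $\zeta$ will do.

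Third, for $\sigma<\tau$ the points $Y_{ij}(\sigma)$ with $i\neq j$ avoid all relative curves of the continuation. Since $1-\alpha(\sigma)>0$, this holds for almost every $\zeta'$.

{\bf Step 3.} The required forces. \\
Put $X(t)=Y(\sigma(t))$, where $\dot\sigma=\ell(\sigma)>0$ and $\ell(\tau)=1$. We choose $\ell$ so that the energy
$$\frac1{2N}\sum_i|\dot X_i|^2+\frac1{2N^2}\sum_{i,j}U_k(X_{ij})$$
is constant. Let $F_i=-\frac1N\sum_j\nabla U_k(X_{ij})$. Differentiating the energy and using (d), we get $|\ell'|\lesssim\max|Y_i''|+\max|F_i|\lesssim\tau$. So $X$ is defined on an interval $[0,t_*]$ with $t_*\le2\tau$.

The vectors $A_i=\ddot X_i-F_i$ satisfy $\sum A_i=0$, $\sum A_i\cdot\dot X_i=0$ and $|A_i|\lesssim\tau$. Lemma \ref{landau} gives smooth $g_{ij}(t)=O(\tau)$, which vanish unless the pair is fast. For $\sigma\le\tau/2$ we have $Y''=0$, and the positions are within $O(1/n)$ of the uniform law. On that part $F_i$, $A_i$ and $g_{ij}$ therefore tend uniformly to $0$ as $n\to\infty$.

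We take $N_{k+1}=N$, $Z^{k+1}=(X(0),\dot X(0))$ and $\lambda_{k+1}=\ell(0)\lambda_k$. Then (a) holds at rank $k+1$ with $\delta_{k+1}=C/n$. Since $|\ell(0)-1|\lesssim\tau_k^2$, the $\lambda_k$ converge in $[1,2]$.

{\bf Step 4.} The new potential. \\
Let $\Gamma$ be the union of the fast relative curves. Extend them and the $g_{ij}$ smoothly to slightly negative times. Let $\eps$ be very small. For $x$ within $\eps$ of the curve $X_{ij}$, let $t$ be the parameter of the nearest point, and put
$$\Psi(x)=-\chi\big(|x-X_{ij}(t)|/\eps\big)\,\chi_\eps(t)\ g_{ij}(t)\cdot\big(x-X_{ij}(t)\big).$$
Here $\chi$ equals $1$ near $0$ and vanishes beyond $1/2$. The cutoff $\chi_\eps$ equals $1$ on $[0,t_*-\eps]$, is supported in $(-\eps,t_*)$, and varies on the scale $\eps$. Put $\Psi=0$ elsewhere, and let $U_{k+1}=U_k+\Psi$.

The function $\Psi$ is smooth and even. Since $g_{ij}\perp\dot X_{ij}$, we have $-\nabla\Psi(X_{ij}(t))=g_{ij}(t)$ for $0\le t\le t_*-\eps$. As $\eps\to0$,
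\begin{equation}\label{size}
|\nabla\Psi|\le C|g_{ij}(t)|+o(1),\qquad|\nabla^2\Psi|=O(1/\eps),\qquad|\operatorname{supp}\Psi|=O(\eps^{d-1}),
\end{equation}
where $C$ depends only on $d$.

By Step 2, the solution for $U_{k+1}$ starting from $Z^{k+1}$ is exactly $X$ until time $t_*-\eps$. Each fast pair then leaves its own tube in a time $O(\eps)$. At positive times the continuation does not meet $\Gamma$. So, as $\eps\to0$, the solution converges to $X$ followed by the continuation. This gives (b) at rank $k+1$, with $T_{k+1}=t_*+T_k$. The first and third properties of Step 2 give (c).

{\bf Step 5.} Property (d) at rank $k+1$. \\
Consider the paths \eqref{plan} that lead to $Z^{k+1}$, built from an $n'$-lattice. Their positions are within $O(\delta_{k+1})$ of the uniform law. So $U_k$ contributes $\lesssim\|\nabla^2U_k\|_\infty/n$, which is less than $\tau_{k+1}/2$ if $n$ was chosen large.

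It remains to bound the contribution of $\Psi$. There is $\sigma_1<\tau_{k+1}$, independent of $\eps$ and $n'$, such that for $\sigma\ge\sigma_1$ all relative positions lie in a small neighbourhood of the points $X_{ij}(0)$. By Step 2, this neighbourhood meets the tubes only near their initial points. There, by Step 3 and \eqref{size}, $|\nabla\Psi|\le\tau_{k+1}/4$ for $n$ large and $\eps$ small.

For $\sigma\le\sigma_1$, we have $1-\alpha(\sigma)\ge\alpha_1>0$. Among the particles with a given parent, the position is an affine function, of ratio $1-\alpha(\sigma)$, of the position of a freely moving lattice point. These lattice points become uniformly distributed as $n'\to\infty$. So for large $n'$, the proportion of particles in any translate of $\operatorname{supp}\Psi$ is $O(N_{k+1}\alpha_1^{-d}\eps^{d-1})$. For small $\eps$, this gives (d).

{\bf Step 6.} Conclusion. \\
The increments of $\nabla U_k$ are $O(\tau_k)$ in $L^\infty$, so $U_k$ converges in $C^1$ to a potential $U$. By \eqref{size} and interpolation, the $W^{s,p}$ norm of the $k$th increment is at most $C_{s,p}C_k\,\eps_k^{(d-1)/p-s}$, where $C_k$ does not depend on $\eps_k$. We choose $\eps_k$ with $C_k\eps_k^{1/(k+1)}\le2^{-k}$. This proves the regularity in i., and the a.e. flow is given by \cite{DPL}.

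Let $B_k$ be a small ball around $Z^k$, all of whose points satisfy (b) for $U_k$ and are within $2\delta_k$ of $f_{\lambda_k}$. Let $\Phi$ and $\Phi_k$ be the $N_k$-particle flows for $U$ and $U_k$. The flow $\Phi$ preserves Lebesgue measure, and $\nabla U_k$ is Lipschitz. Gronwall's lemma therefore gives
$$\int_{B_k}\sup_{t\le T}|\Phi-\Phi_k|\le C'_k\,\|\nabla U-\nabla U_k\|_{L^1}.$$
The constant $C_k'$ is known before the later thicknesses are chosen. We take these so small that $|\Phi-\Phi_k|\le c_1/2$ on a subset $S_k$ containing half of $B_k$. Since $T_k\le4c_0\le T$, part ii. holds with $\lambda=\lim\lambda_k$ and $c=c_1/2$.
\end{proof}

\end{document}
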